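# Nonnegatively curved reversible Markov chains: the Poincaré inequality holds, volume doubling fails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider reversible Markov chains with nonnegative Wasserstein (Ollivier–Ricci) curvature whose positive transition probabilities are bounded below. We prove that every such chain satisfies the scale-invariant Poincaré inequality on all balls. This was open even for simple random walk on bounded-degree graphs. We deduce that volume growth decides recurrence. We also show that volume doubling, diffusivity, Gaussian heat kernel bounds and the parabolic Harnack inequality are equivalent for these chains. Finally, we show that these four properties can fail, even on a graph of degree at most eight with weights bounded above and below.

## 1. Introduction

### Setting

Let $P$ be an irreducible Markov kernel on a finite or countable set $V$, reversible with respect to a measure $m>0$. Write $x\sim y$ if $x\ne y$ and $P(x,y)>0$. Let $d$ be the resulting graph distance, and put
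$$w(x,y)=m(x)P(x,y),\qquad L=P-I,\qquad \widehat P=\tfrac12(I+P).$$
We assume throughout that
$$p:=\inf_{x\sim y}P(x,y)>0 .$$
Closed balls $B(x,r)$ are then finite, and we write $v(x,r)=m(B(x,r))$. For an edge $e=\{x,y\}$ put $w(e)=w(x,y)$ and $|\nabla u(e)|=|u(x)-u(y)|$. We denote by $(X_n)$ the chain with kernel $\widehat P$.

The chain is **nonnegatively curved** if $\widehat P$ maps 1-Lipschitz functions to 1-Lipschitz functions. By Kantorovich duality this is Ollivier's condition $W_1(\widehat P(x,\cdot),\widehat P(y,\cdot))\le d(x,y)$ [17]. It is also equivalent to nonnegativity of Joulin's Wasserstein curvature [13] for the jump process with generator $L$; see [16]. Simple random walk on a graph of maximum degree $\Delta$ has $w\equiv1$ and $p=1/\Delta$. In that case the condition is nonnegative Lin–Lu–Yau curvature.

### Previous results

Joulin [13] derived deviation inequalities from positive Wasserstein curvature, noting that the functional inequalities available for diffusions were largely missing for jump processes. On a manifold with nonnegative Ricci curvature, the two basic inequalities are Bishop–Gromov volume doubling and Buser's Poincaré inequality on balls [5]. Ollivier asked for a discrete Bishop–Gromov theorem [18, Problem L].

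Salez [20] excluded bounded-degree nonnegatively curved expanders. Subexponential growth bounds were obtained in [12, 22], and polynomial growth of transitive graphs in [4]. Bai, Cheng and Hua [1] proved polynomial growth for all bounded-degree unweighted graphs. Ding, Liu and Zhou [9] proved that
$$|B(x,r)|\le(1+r)^{2/p}\tag{1}$$
in a setting that includes ours. They also report a proof of polynomial growth announced by Brena, Hutchcroft and Münch.

Münch [14, 15] proved spectral gap and isoperimetric estimates for finite chains. These are global. They cannot be applied to a ball, because restricting the chain to a ball need not preserve curvature.

The Poincaré inequality, volume doubling and the Cheng–Yau gradient estimate are recorded as open in [2], already for unweighted graphs. Hutchcroft and Münch conjectured that the walk on such graphs is diffusive [12, Conjecture 5.1]. Under the different, Bakry–Émery, curvature condition, doubling and the Poincaré inequality were proved in [10].

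### Results

**Theorem A (Poincaré inequality).** *Suppose the chain is nonnegatively curved. For all $o\in V$, $r\ge1$, $q\in[1,\infty)$ and $u:V\to\mathbb R$,*
$$\inf_{c\in\mathbb R}\sum_{x\in B(o,r)}|u(x)-c|^q\,m(x)\ \le\ \frac{(8r)^q}{p^{(q+1)/2}}\sum_{e\subset B(o,\,9r/\sqrt p)}|\nabla u(e)|^q\,w(e).$$

No bound on $m$ or on its growth is assumed. For $q=1$ the order $r/p$ is optimal, as a step function on $\mathbb Z$ shows. A first consequence is the discrete form of Varopoulos's criterion for manifolds [21].

**Corollary B (recurrence).** *An infinite nonnegatively curved chain is transient if and only if $\sum_{n\ge1}n/v(o,n)<\infty$.*

The next theorem identifies exactly when the rest of the Riemannian picture holds.

**Theorem C.** *For an infinite nonnegatively curved chain, the following are equivalent. In each statement the constants are independent of the vertices, radii and times.*

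1. *Volume doubling: $v(x,2r)\le Cv(x,r)$.*
2. *Diffusivity: $\mathbb E_x\,d(x,X_n)^2\le Cn$.*
3. *Gaussian bounds: for $n\ge\max\{1,d(x,y)\}$,*
$$\frac{c\,m(y)}{v(x,\sqrt n)}e^{-Cd(x,y)^2/n}\le\widehat P^n(x,y)\le\frac{C\,m(y)}{v(x,\sqrt n)}e^{-c\,d(x,y)^2/n}.$$
4. *The parabolic Harnack inequality for $\widehat P$, in the sense of [7].*

These properties fail for biased random walk on $\mathbb Z$, whose weights grow exponentially. The real question concerns weights bounded above and below, for which (1) gives polynomial volume growth. The answer is still negative.

**Theorem D (counterexample).** *There is an infinite nonnegatively curved reversible chain with degrees at most $8$, $p\ge1/48$ and $1/12\le m\le16$, for which the following hold. For some vertex $o$, some $c>0$ and some sequences $r_k,s_k\to\infty$,*
$$|B(o,2r_k)|\ge c\,r_k^{1/160}\,|B(o,r_k)|,\qquad \mathbb E_o\,d(o,X_{s_k})^2\ge c\,s_k\log s_k .$$
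*The elliptic Harnack inequality and the Cheng–Yau estimate also fail. Moreover, steps from any two adjacent vertices can be coupled so that they almost surely end at distance at most one.*

The order $s\log s$ is the largest possible. Indeed, when $m$ is bounded above and below, (1) and the Varopoulos–Carne bound $\widehat P^s(x,y)\le2\sqrt{m(y)/m(x)}\,e^{-d(x,y)^2/2s}$ [6] give $\mathbb E_x\,d(x,X_s)^2\le Cs\log s$ for $s\ge2$.

Thus nonnegative curvature behaves here like the dimension-free condition $CD(0,\infty)$ for metric measure spaces, which gives a local Poincaré inequality [19] but not doubling.

**What remains open.** The example in Theorem D is weighted, so it does not decide the doubling conjecture for *unweighted* graphs stated in [1]. For those graphs, Theorem A settles the Poincaré question, and Theorem C shows that doubling is equivalent to the diffusivity conjectured in [12].

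## 2. Proof of the Poincaré inequality

Given a cut, we construct a bounded function that is superharmonic on one side and subharmonic on the other. Following its gradient flow carries the mass of one side across the cut along short paths with low congestion.

The first step adapts the fixed-point method with extremal Lipschitz extensions of Hua and Münch [11] and Münch's Laplacian separation principle [15]. The new ingredients are the truncation at $\pm R$ and the random paths, which together make the argument local.

**Lemma 1.** *Let $A\subset V$ and $R>0$. There is a 1-Lipschitz function $f:V\to[-R,R]$ such that:*

* *(a) $Lf\le0$ on $A$, and $Lf\ge0$ on $A^c$.*
* *(b) If $x$ and all its neighbours lie in $A$, and $f(x)<R$, then $f(y)=f(x)-1$ for some $y\sim x$.*
* *(c) If $x$ and all its neighbours lie in $A^c$, and $f(x)>-R$, then $f(y)=f(x)+1$ for some $y\sim x$.*

*Proof.* Let $K$ be the set of endpoints of edges joining $A$ to $A^c$. Let $\mathcal F$ be the set of 1-Lipschitz functions $V\to[-R,R]$. It is a complete lattice under the pointwise order. For $g\in\mathcal F$ define
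$$Sg(x)=\begin{cases}\min\big\{R,\ \inf_{k\in K}\,(g(k)+d(x,k))\big\},&x\in A,\\[2pt] \max\big\{-R,\ \sup_{k\in K}\,(g(k)-d(x,k))\big\},&x\in A^c.\end{cases}$$
Then $Sg\ge g$ on $A$, $Sg\le g$ on $A^c$, and $Sg=g$ on $K$. Every edge has both endpoints in $A$, both in $A^c$, or both in $K$. Hence $Sg\in\mathcal F$.

By the curvature assumption, $\widehat P$ also maps $\mathcal F$ to itself. Both maps preserve order, so the Knaster–Tarski theorem gives $f\in\mathcal F$ with $f=S\widehat Pf$. In particular $f\ge\widehat Pf$ on $A$ and $f\le\widehat Pf$ on $A^c$, which is (a).

Let $x$ be as in (b), so that $x\notin K$, and put $g=\widehat Pf$. Since $f(x)<R$ and balls are finite, $f(x)=g(k)+d(x,k)$ for some $k\in K$. Let $y$ be the next vertex on a geodesic from $x$ to $k$. Then $y\in A$, so $f(y)\le g(k)+d(y,k)=f(x)-1$. Equality holds because $f$ is 1-Lipschitz. The proof of (c) is symmetric. ∎

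Fix $o\in V$ and $r\ge1$, and put
$$B=B(o,r),\qquad B^*=B(o,9r/\sqrt p),\qquad N=8r/\sqrt p .$$
Say that a set $A$ **drains** if for each $x\in A\cap B$ there is a random self-avoiding path $\gamma_x$ from $x$ to $A^c$, of length at most $N$, such that
$$\sum_{x\in A\cap B}m(x)\,\mathbb P(e\in\gamma_x)\le\frac{8r}{p}\,w(e)\qquad\text{for every edge }e.\tag{2}$$
These paths stay in $B^*$, so the property depends only on $A\cap B^*$.

**Proposition 2.** *For every $A\subset V$, at least one of $A$ and $A^c$ drains.*

*Proof.* Take $f$ from Lemma 1 with $R=r+1$. Replacing $(A,f)$ by $(A^c,-f)$ if necessary, assume $f(o)\le0$. We show that $A$ drains. Since $f\le r$ on $B$, the set $\Omega=\{x\in A:f(x)<R\}$ contains $A\cap B$.

*The flow.* For $x\in\Omega$ and $y\sim x$ define
$$\delta(x,y)=\begin{cases}(f(x)-f(y))_+,&y\in A,\\ 1,&y\notin A,\end{cases}\qquad J(x,y)=w(x,y)\delta(x,y),\qquad \nu(x)=\sum_{y\sim x}J(x,y).$$
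Set $J=0$ on all other pairs. If $J(x,y)>0$, then $y\in\Omega$ or $y\notin A$.

By Lemma 1(b), each $x\in\Omega$ has a neighbour $x'$ with $\delta(x,x')=1$. Fix one such neighbour. In particular $\nu>0$ on $\Omega$. For $y\in\Omega$, the inequality $Lf(y)\le0$ and the symmetry of $w$ give
$$\sum_{x\in\Omega}J(x,y)\le\sum_xw(y,x)(f(x)-f(y))_+\le\sum_xw(y,x)(f(y)-f(x))_+\le\nu(y).\tag{3}$$

For $x\in A\cap B$, define a random path $\Gamma_x=(x_0,x_1,\dots)$ as follows. Put $x_0=x$ and $x_1=x'$. Afterwards move from $y$ to $z$ with probability $J(y,z)/\nu(y)$. Stop at the first time $\tau$ at which the path leaves $A$. The function $f$ strictly decreases along steps inside $A$, so the path is self-avoiding.

*Length.* Telescoping gives
$$\sum_{i<\tau}\delta(x_i,x_{i+1})\le r+R+1\le4r .$$
The first step has $\delta=1$. By Cauchy–Schwarz, a later step from $y$ has mean value of $\delta$ equal to
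$$\frac{\sum_{z\sim y}P(y,z)\delta(y,z)^2}{\sum_{z\sim y}P(y,z)\delta(y,z)}\ \ge\ \Big(\sum_{z\sim y}P(y,z)\delta(y,z)^2\Big)^{1/2}\ \ge\ \sqrt p .$$
Therefore $\sqrt p\,\mathbb E\tau\le4r$, and $\mathbb P(\tau\le N)\ge1/2$.

*Congestion.* We claim that, for every edge $e$,
$$\sum_{x\in A\cap B}w(x,x')\,\mathbb P(e\in\Gamma_x)\le4r\,w(e).\tag{4}$$
At most one orientation $(a,b)$ of $e$ has $J(a,b)>0$, and we may assume that one does. By (3), the kernel $J^*(y,x)=J(x,y)/\nu(y)$ is sub-Markov on $\Omega$. An initial segment $(x_0,\dots,x_n)$ with $x_0\in A\cap B$, $x_1=x_0'$ and $(x_{n-1},x_n)=(a,b)$ contributes to the left side of (4) the amount
$$J(x_0,x_1)\prod_{i=1}^{n-1}\frac{J(x_i,x_{i+1})}{\nu(x_i)}=J(a,b)\prod_{i=1}^{n-1}J^*(x_i,x_{i-1}).$$
Let $(Y_j)$ be the killed chain with kernel $J^*$ and $Y_0=a$, and set $Y_{-1}=b$. Summing over initial segments, the left side of (4) equals
$$J(a,b)\;\mathbb E\,\#\{j\ge0:\ Y_j\in A\cap B,\ Y_{j-1}=(Y_j)'\}.$$
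The sequence $(f(Y_j))_{j\ge0}$ is increasing and starts at or above $-R$. At each counted index $j\ge1$ it has just increased by $1$, and its value is at most $r$. So at most $1+r+R\le4r$ indices are counted. Since $J(a,b)\le w(e)$, this proves (4).

Let $\gamma_x$ be $\Gamma_x$ conditioned on $\tau\le N$. Conditioning multiplies probabilities by at most $2$, and $m(x)\le w(x,x')/p$. Hence (4) implies (2). ∎

**Proof of Theorem A.** We first find a level at which both sides drain. Among the finitely many values of $u$ on $B^*$, let $c$ be the smallest for which $\{u>c\}$ drains. It exists because the largest value qualifies vacuously.

The set $\{u<c\}$ also drains. This is vacuous if $c=\min_{B^*}u$. Otherwise let $c^-$ be the preceding value of $u$ on $B^*$. Since $\{u>c^-\}$ does not drain, Proposition 2 shows that $\{u\le c^-\}$ does. This set agrees with $\{u<c\}$ on $B^*$.

We finish with the usual path argument [8]. Let $g$ be $(u-c)_+$ or $(u-c)_-$, and take paths draining $\{g>0\}$. For $x\in B$ with $g(x)>0$, the function $g$ vanishes at the end of $\gamma_x$. Hölder's inequality gives
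$$g(x)^q\le N^{q-1}\sum_{e\in\gamma_x}|\nabla g(e)|^q.$$
Taking expectations and using (2),
$$\sum_{x\in B}g(x)^qm(x)\le N^{q-1}\,\frac{8r}{p}\sum_{e\subset B^*}|\nabla g(e)|^qw(e).$$
Add the two inequalities, and use $|\nabla(u-c)_+|^q+|\nabla(u-c)_-|^q\le|\nabla u|^q$. ∎

## 3. Proof of the recurrence criterion

Let $\mathcal E(u)=\sum_e|\nabla u(e)|^2w(e)$. Let $\operatorname{Cap}(o)$ be the infimum of $\mathcal E(u)$ over finitely supported $u:V\to[0,1]$ with $u(o)=1$. The chain is transient exactly when $\operatorname{Cap}(o)>0$. Corollary B therefore follows from the two-sided estimate
$$\tfrac14\Sigma\ \le\ \operatorname{Cap}(o)^{-1}\ \le\ C_p\Sigma,\qquad \Sigma:=\sum_{k\ge0}\frac{4^k}{v(o,2^k)},$$
where $C_p$ denotes a constant depending only on $p$.

The lower bound is classical and needs no curvature. Let $\phi_0=1_{\{o\}}$. For $k\ge1$ let $\phi_k=\min\{1,(2-2^{1-k}d(o,\cdot))_+\}$. The gradients of these functions have disjoint supports, and $\mathcal E(\phi_k)\le4^{1-k}v(o,2^k)$. Optimizing over finite convex combinations gives the bound.

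For the upper bound we may assume $\Sigma<\infty$, so that $m(V)=\infty$. Let $u$ be admissible. Put $B_{-1}=\{o\}$ and $B_k=B(o,2^k)$ for $k\ge0$. Let $M_k$ be an $m$-median of $u$ on $B_k$, and let $t_k=\min_{j\le k}M_j$. Then $t_{-1}=1$, and $t_k=0$ for large $k$.

Let $u_k$ be $u$ truncated to the interval $[t_k,t_{k-1}]$. These intervals have disjoint interiors, so $\sum_k\mathcal E(u_k)\le\mathcal E(u)$. If $t_k<t_{k-1}$, then $u_k=t_{k-1}$ on at least half the mass of $B_{k-1}$, and $u_k=t_k$ on at least half the mass of $B_k$. Theorem A on $B_k$, with $q=2$, gives
$$\tfrac14\,m(B_{k-1})\,(t_{k-1}-t_k)^2\le C_p4^k\,\mathcal E(u_k).$$
By Cauchy–Schwarz,
$$1=\Big(\sum_{k\ge0}(t_{k-1}-t_k)\Big)^2\le C_p\,\mathcal E(u)\sum_{k\ge0}\frac{4^k}{m(B_{k-1})}.$$
Finally, $m(y)\le w(x,y)/p$ for $y\sim x$, which implies
$$v(o,j+1)\le(1+1/p)\,v(o,j)\qquad(j\ge0).\tag{5}$$
Using (5) for the term $k=0$, the last sum is at most $C_p\Sigma$. ∎

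## 4. Doubling is equivalent to diffusivity

The following volume comparison holds at each centre and scale. The ratio $r^2/\mathbb E_o\tau$ plays the role of the dimension.

**Proposition 3.** *Suppose the chain is nonnegatively curved. Let $r\ge1$ be an integer, and let $\tau$ be the exit time of $(X_n)$ from $B(o,r)$. Then*
$$v(o,6r)\le\exp\Big(\frac{20\,r^2}{p\,\mathbb E_o\tau}\Big)\,v(o,3r).$$

*Proof.* Put $K=B(o,r)$. We may assume $K\ne V$, so that $\mathbb E_o\tau<\infty$. We use a one-sided version of the separation principle of [15].

Consider the compact convex set of functions $g:K\to\mathbb R$ that are 1-Lipschitz for $d$ and vanish at $o$. Let $\bar g(x)=\min_{k\in K}(g(k)+d(x,k))$ be the largest 1-Lipschitz extension of $g$. The map
$$g\longmapsto\big(\widehat P\bar g-\widehat P\bar g(o)\big)\big|_K$$
is continuous and preserves this set. Take a Brouwer fixed point $g$, and put $f=\bar g$ and $\lambda=\widehat Pf(o)$.

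The function $\widehat Pf-\lambda$ is a 1-Lipschitz extension of $g$. Hence $\widehat Pf-f=\lambda$ on $K$, and $\widehat Pf-f\le\lambda$ everywhere. Optional stopping gives $\lambda\,\mathbb E_o\tau=\mathbb E_of(X_\tau)\le2r$. Therefore
$$Lf\le\Lambda:=4r/\mathbb E_o\tau\qquad\text{on }V.$$

The sets $F_s=\{f\le s\}$ satisfy $B(o,s)\subset F_s\subset B(o,s+2r)$. Let $s\ge r$. Each $y\in F_{s+1}\setminus F_s$ lies outside $K$, so it has a neighbour $x$ with $f(x)=f(y)-1\le s$. Summation by parts gives
$$p\,m(F_{s+1}\setminus F_s)\le\sum_{x\in F_s,\ y\notin F_s}w(x,y)\big(f(y)-f(x)\big)=\sum_{x\in F_s}Lf(x)\,m(x)\le\Lambda\,m(F_s).$$
Iterating from $s=r$ to $s=6r-1$, we obtain $v(o,6r)\le(1+\Lambda/p)^{5r}v(o,3r)$. ∎

**Proof of Theorem C.** We use Delmotte's theorem [7]. It applies to reversible kernels whose entries are bounded below on all pairs at distance at most one, and so to $\widehat P$. It states that each of properties 3 and 4 is equivalent to the conjunction of doubling and
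$$\inf_c\sum_{B(o,r)}|u-c|^2m\le Cr^2\sum_{e\subset B(o,2r)}|\nabla u(e)|^2w(e)\qquad\text{for all }o,r,u.\tag{6}$$

*Doubling implies (6).* This is a standard covering argument. Put $s=r\sqrt p/36$. If $s<1$, then $B(o,r)$ has bounded cardinality and all its vertex and edge weights are comparable, so (6) is immediate.

Otherwise take a maximal $s$-separated set $\{x_i\}$ in $B(o,r)$. By doubling it has bounded cardinality, and each $v(x_i,s)$ is comparable to $v(o,r)$. Apply Theorem A on $B(x_i,4s)$, with minimizer $c_i$. The enlarged ball lies in $B(o,2r)$.

If $d(x_i,x_j)\le3s$, then both $B(x_i,4s)$ and $B(x_j,4s)$ contain $B(x_j,s)$. Hence $|c_i-c_j|^2v(o,r)$ is bounded by the right side of (6), for a suitable $C$. Such pairs connect the set $\{x_i\}$, and (6) follows.

Thus properties 1, 3 and 4 are equivalent. They imply property 2, by summing the Gaussian upper bound over dyadic annuli.

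*Diffusivity implies doubling.* Let $C$ be the constant in property 2, let $r\ge1$ be an integer, and put $n=\lfloor r^2/(16C)\rfloor$. Then $\mathbb P_x(d(x,X_j)>r/2)\le1/4$ for all $x$ and all $j\le n$. The strong Markov property at the exit time $\tau$ of $B(o,r)$ gives
$$\tfrac34\,\mathbb P_o(\tau\le n)\le\mathbb P_o\big(d(o,X_n)>r/2\big)\le\tfrac14 .$$
So $\mathbb E_o\tau\ge\frac23(n+1)\ge r^2/(24C)$, and Proposition 3 yields $v(o,6r)\le e^{480C/p}v(o,3r)$. Applying this at $r$ and $2r$ gives doubling for all radii at least $3$. Smaller radii are covered by (5). ∎

## 5. The counterexample

The graph is a thin horn in $\mathbb Z^2$ whose width grows exponentially, at a tiny rate, over very long stretches. Without a curvature condition, superdiffusive reversible walks in $\mathbb Z^d$ go back to Barlow and Perkins [3].

The difficulty is to widen the horn while keeping reversibility, bounded weights and exactly nonnegative curvature. We give each column a small positive curvature, which absorbs the errors caused by slowly changing its stationary law. A new row is created by splitting the top vertex in two.

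**Proposition 4.** *There is an absolute constant $\eta\in(0,1)$ with the following property. Let $(\ell_x)_{x\ge0}$ be a nondecreasing log-concave sequence with*
$$\ell_0\ge3,\qquad \ell_{x+1}-\ell_x\le\eta\,\ell_x^{-3}.\tag{7}$$
*Let $V=\{(x,y)\in\mathbb Z^2:x\ge0,\ 1\le y\le\ell_x\}$, with two points adjacent when their sup-norm distance is $1$. There is a reversible kernel $P$ with this graph such that:*

* *(a) $p\ge1/48$, $\ 1/12\le m\le16$, and column $x$ has total mass $\ell_x$.*
* *(b) The first coordinate is a birth–death chain with $Q(x,x+1)=1/4$ and $Q(x,x-1)=\ell_{x-1}/(4\ell_x)$, where $\ell_{-1}=0$.*
* *(c) Steps from adjacent vertices can be coupled so that they end at equal or adjacent vertices.*

Property (c) shows that $P$, and hence $\widehat P$, preserves 1-Lipschitz functions.

*Proof.* **Step 1: a chain in each column.** Put
$$\varepsilon_y=\frac1{100y^2},\qquad \alpha_y=\frac15+\varepsilon_y,\qquad \beta_y=\frac15-\varepsilon_y .$$
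Then
$$\varepsilon_y-\varepsilon_{y+1}\ge\frac1{50(y+1)^3}.\tag{8}$$
Let $n_x=\lfloor\ell_x\rfloor$ and $t_x=\min\{1,(3(\ell_x-n_x)-1)_+\}$. By (7), each passage from column $x$ to column $x+1$ is of one of two kinds:

* a *slow step*: $n_{x+1}=n_x$ and $|t_{x+1}-t_x|\le3\eta\,n_x^{-3}$;
* a *split*: $n_{x+1}=n_x+1$, $\ t_x=1$ and $t_{x+1}=0$.

Writing $n=n_x\ge3$ and $t=t_x$, define $b_x(1)=0$, $\ b_x(y)=\beta_y$ for $2\le y\le n-2$, and
$$b_x(n-1)=t\beta_{n-1}+(1-t)\frac{\beta_{n-1}}{1-\alpha_{n-1}},\qquad b_x(n)=t\beta_n+(1-t)(1-\alpha_{n-1}).$$
The following inequalities hold for $t=0$ and $t=1$, hence for all $t$:
$$\begin{gathered}b_x(y+1)-b_x(y)\ge\varepsilon_y-\varepsilon_{y+1}\quad\text{and}\quad b_x(y)\le0.26\qquad(1\le y<n),\\ \beta_y\le b_x(y)\le0.8\qquad(2\le y\le n).\end{gathered}\tag{9}$$

Let $T_{x,x}$ be the birth–death kernel on $\{1,\dots,n\}$ that moves up from $y<n$ with probability $\alpha_y$ and down from $y$ with probability $b_x(y)$. It is reversible for the measure given by
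$$\mu_x(1)=1,\qquad \mu_x(y+1)=\mu_x(y)\,\alpha_y/b_x(y+1).$$
We have $1\le\alpha_y/\beta_{y+1}\le1+0.11y^{-2}$. By (9), the last two ratios $\alpha_y/b_x(y+1)$ are at least $3/4$ and $1/4$ respectively. Hence $1/6\le\mu_x\le2$, and the normalized law $\pi_x$ satisfies
$$\frac1{12n_x}\le\pi_x(y)\le\frac{12}{n_x}.\tag{10}$$

**Step 2: kernels between columns.** We construct a coupling $\gamma$ of $\pi_x$ and $\pi_{x+1}$ supported on $|y-y'|\le1$, and set
$$T_{x,x+1}(y,y')=\frac{\gamma(y,y')}{\pi_x(y)},\qquad T_{x+1,x}(y',y)=\frac{\gamma(y,y')}{\pi_{x+1}(y')}.\tag{11}$$
Put $n=n_x$ and $e_x=10^{-3}n_x^{-3}$.

*At a slow step*, let $F(y)=\sum_{z\le y}(\pi_x(z)-\pi_{x+1}(z))$. For $1\le y<n$ put
$$\gamma(y,y+1)=\alpha_y\pi_x(y),\qquad \gamma(y+1,y)=\alpha_y\pi_x(y)-F(y).$$
Choose the diagonal entries so that the first marginal is $\pi_x$. The second marginal is then $\pi_x(y)-F(y)+F(y-1)=\pi_{x+1}(y)$.

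The measures $\mu_x$ and $\mu_{x+1}$ differ only at the top two sites, and there by $O(\eta n^{-3})$. Therefore $\|\pi_x-\pi_{x+1}\|_1$ and $\max|F|$ are $O(\eta n^{-4})$. By (10), corresponding entries of the four matrices $T_{x,x}$, $T_{x,x+1}$, $T_{x+1,x}$ and $T_{x+1,x+1}$ differ by $O(\eta n^{-3})$. All implied constants are absolute. **Fix $\eta$ so that these differences are at most $e_x$.**

*At a split*, the definition of $b_{x+1}$ gives
$$\mu_{x+1}(y)=\mu_x(y)\ \ (y<n),\qquad \mu_{x+1}(n)=(1-\alpha_n)\mu_x(n),\qquad \mu_{x+1}(n+1)=\alpha_n\mu_x(n).$$
In particular the total masses agree. Start from the symmetric matrix $\pi_x(y)T_{x,x}(y,y')$, and move mass $\alpha_n\pi_x(n)$ from the entry $(n,n)$ to the entry $(n,n+1)$. This defines $\gamma$.

The kernel $T_{x,x+1}$ then has the same up and down probabilities as $T_{x,x}$, except that it moves up from $n$ with probability $\alpha_n$. The kernel $T_{x+1,x}$ has the same up and down probabilities as $T_{x+1,x+1}$, except that it never moves up from $n$ and always moves down from $n+1$.

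*Summary.* For $|x-x'|\le1$ and $y\le n_x$, write $U=T_{x,x'}(y,y+1)$ and $D=T_{x,x'}(y,y-1)$. In every case,
$$\begin{aligned}&U=0\ \text{ if }y\ge n_{x'},&&\text{and otherwise }\ |U-\alpha_y|\le e_x;\\ &D=1\ \text{ if }y>n_{x'},&&\text{and otherwise }\ |D-b_x(y)|\le e_x.\end{aligned}\tag{12}$$
We also need the following fact:
$$\text{if }y\le n_x\text{ and }y<n_z\text{ for some }z\le x+2,\text{ then }b_x(y)\le0.26.\tag{13}$$
For $y<n_x$ this is in (9). For $y=n_x$, a split occurs within two steps after $x$. So either $t_x=1$, or the next step is slow and $t_{x+1}=1$. In both cases $b_x(y)\le\beta_y+e_x$.

By (9), (12) and (13),
$$T_{x,x'}(y,y')\ge1/6\qquad\text{whenever }1\le y'\le n_{x'}\text{ and }|y-y'|\le1.\tag{14}$$
For $y'=y\pm1$ this is immediate. For $y'=y$, either $U=0$ and $D\le0.81$, or $U\le0.22$ and $D\le0.27$. In particular, all the matrices constructed are Markov kernels.

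**Step 3: the chain.** With $Q$ as in (b), define
$$P\big((x,y),(x',y')\big)=Q(x,x')\,T_{x,x'}(y,y'),\qquad m(x,y)=\ell_x\pi_x(y).$$
Since $Q$ is reversible for $\ell$, (11) shows that $P$ is reversible for $m$. We have $Q(x,x')\ge1/8$ whenever $x,x'\ge0$ and $|x-x'|\le1$. So (10) and (14) give (a), and show that $P$ has the stated graph. Property (b) holds by construction.

**Step 4: the coupling.** A step with up and down probabilities $U$ and $D$ can be generated from a uniform variable $\omega\in[0,1]$: move down if $\omega<D$, and up if $\omega>1-U$.

Let $(x,y)$ and $(\tilde x,\tilde y)$ be adjacent. Generate both horizontal steps from one uniform variable. The up probability of $Q$ is constant, and its down probability is nondecreasing by log-concavity. The new columns therefore satisfy $|x'-\tilde x'|\le1$, and so $|n_{x'}-n_{\tilde x'}|\le1$.

Given $x'$ and $\tilde x'$, generate both vertical steps from a second, independent uniform variable. Denote their up and down probabilities by $U,D$ and $\tilde U,\tilde D$. We must show that the new heights differ by at most one. By symmetry there are two cases.

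*Case $\tilde y=y$.* It suffices to show $U+\tilde D\le1$, since $\tilde U+D\le1$ then follows by symmetry. We may assume $U>0$. Then $y<n_{x'}$, so $y\le n_{\tilde x'}$. As $x'\le\tilde x+2$, (12) and (13) give $\tilde D\le0.27$, while $U\le0.22$.

*Case $\tilde y=y+1$.* It suffices to show $\tilde U\le U$ and $\tilde D\ge D$. The increment of the upper point is then at most that of the lower point, so the new height difference lies in $\{-1,0,1\}$.

Put $n=\min\{n_x,n_{\tilde x}\}$ and $e=10^{-3}n^{-3}$, so that $e_x,e_{\tilde x}\le e$. Since $y\le n$ and $n\ge3$, (8) gives $\varepsilon_y-\varepsilon_{y+1}\ge8e$.

If $y\ge n_{x'}$, then $y+1\ge n_{\tilde x'}$ and $\tilde U=0$. Otherwise
$$\tilde U\le\alpha_{y+1}+e\le\alpha_y-e\le U.$$

If $y>n_{x'}$, then $y+1>n_{\tilde x'}$ and $\tilde D=1$. Otherwise, by (12), it is enough to check that
$$b_{\tilde x}(y+1)-b_x(y)\ge2e.$$
When $n_x=n_{\tilde x}$, we have $|b_{\tilde x}-b_x|\le e$, and (9) gives a difference of at least $7e$. When the two columns are separated by a split, we have $b_x(y)\le\beta_y$: either $t_x=1$, or $x$ is the taller column and $y\le n_x-2$. Since $b_{\tilde x}(y+1)\ge\beta_{y+1}$, the difference is at least $8e$. This proves (c). ∎

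**Proof of Theorem D.** Fix an integer $C_0\ge1/\eta$ divisible by $16$. Put
$$H_k=3^{2^k},\qquad R_k=C_0H_k^5,\qquad x_0=0,\qquad x_k=x_{k-1}+R_k .$$
Set $\ell_{x_k}=H_k$, and interpolate $\log\ell$ linearly. Its slope on $[x_{k-1},x_k]$ is $\theta_k=\log H_k/(2R_k)$. These slopes decrease, so $\ell$ is log-concave. For $x_{k-1}\le x<x_k$,
$$\ell_x^3(\ell_{x+1}-\ell_x)\le2\theta_kH_k^4\le1/C_0\le\eta .$$
Take the chain given by Proposition 4, and let $o=(0,1)$. Note that $x\le d(o,(x,y))\le x+y$.

Write $r=r_k=R_k/4$ and $\theta=\theta_k$, so that
$$\theta r=\tfrac1{40}\log(4r/C_0)\longrightarrow\infty .\tag{15}$$
For large $k$ we have $[r,4r]\subset[x_{k-1},x_k]$ and $H_k\le r/2$.

*Doubling fails.* We have $v(o,r)\le2r\ell_r$. The ball $B(o,2r)$ contains all the columns with $5r/4\le x\le3r/2$, so
$$v(o,2r)\ge\tfrac r4\,\ell_r\,e^{\theta r/4}.$$
By (15) the ratio of these volumes is at least $cr^{1/160}$. The same holds for cardinalities, because $1/12\le m\le16$.

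*Diffusivity fails.* Write the first coordinate of $X_j$ as $\xi_j=M_j+A_j$, where $M$ is a martingale, $A$ is predictable, and $M_0=A_0=0$. Then $\mathbb EM_j^2\le j$. The drift at $x$ is $\frac18(1-\ell_{x-1}/\ell_x)$. It is nonnegative everywhere, and at least $\theta/16$ for $x\le x_k$.

Let $s=s_k=\lfloor r/\theta\rfloor$, which is $o(r^2)$ by (15). By Doob's inequality, $\max_{j\le s}|M_j|\le r/64$ with probability tending to one. On this event there are two possibilities. If $\xi$ stays at or below $x_k$ up to time $s$, then $A_s\ge s\theta/16\ge r/32$. If it exceeds $x_k\ge4r$, then $A_s\ge3r$. In both cases $\xi_s\ge r/64$. Hence
$$\mathbb E_o\,d(o,X_s)^2\ge cr^2\ge c\,s\,\theta r\ge c's\log s .$$

*The Harnack and Cheng–Yau inequalities fail.* By Proposition 4(b), the positive function $h(x,y)=e^{-\theta x}$ is harmonic for $x_{k-1}<x<x_k$. In particular it is harmonic on $B(z,r/2)$, where $z=(3r,1)$. On $B(z,r/4)$ we have $\max h/\min h=e^{\theta r/2}\to\infty$. On horizontal edges $r|\nabla\log h|=\theta r\to\infty$, so no estimate of the form $|\nabla\log h|\le C/r$ holds. ∎

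**Remark.** The same graph carries a *non-reversible* nonnegatively curved chain whose transition probabilities are multiples of $1/9$. Take a uniform step in $\{-1,0,1\}^2$, then apply the retraction
$$(x,y)\mapsto\big(x_+,\ \min\{\max\{y,1\},\,n_{x_+}\}\big),$$
which is 1-Lipschitz in the sup-norm. So neither reversibility with bounded weights nor a finite set of transition probabilities is enough for doubling of the counting measure. A proof of the unweighted doubling conjecture cannot rely on either feature alone.
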